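\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}[lem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[lem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\id}{\mathbbm 1}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
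\newcommand{\dG}{\mathrm d\Gamma}\newcommand{\Var}{\mathrm{Var}}
\newcommand{\lr}[1]{\langle #1\rangle}\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Central limit theorem for the lattice Bose gas\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Gaussian fluctuations for the ground state of the Bose--Hubbard model in dimension $d\ge2$, with the phase of the condensate fixed at the boundary. The interaction strength is arbitrary, the density is sufficiently large, and both stay fixed as the volume tends to infinity. Every bounded one-body operator of finite range satisfies a central limit theorem with a polynomial rate. For $d\ge3$, the number of condensed particles has Gaussian fluctuations of order $\sqrt N$. The proof uses neither a spectral gap nor a quasi-free approximation. It rests on an inequality of Brascamp--Lieb type, which we derive from a Lee--Yang property of the ground state.
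\end{abstract}

\section{Introduction}

Bosons on a finite set $\Lambda\subset\Z^d$ are described by a normalized vector $\Psi$ in the Fock space over $\ell^2(\Lambda)$. We write $a_x^*,a_x$ for the creation and annihilation operators, $n_x=a_x^*a_x$ and $\cN=\sum_{x\in\Lambda}n_x$. A self-adjoint operator $B$ on $\ell^2(\Lambda)$ defines the one-body observable
\[
\dG(B)=\sum_{x,y\in\Lambda}B_{xy}\,a_x^*a_y ,
\]
which acts as $\sum_jB_j$ in each sector of fixed particle number. We regard any self-adjoint operator $A$ as a random variable with law $\P(A\in I)=\lr{\Psi,\id_I(A)\Psi}$, and write $\lr A=\lr{\Psi,A\Psi}$.

In the ground state of an ideal gas, $\sum_jB_j$ is a sum of independent random variables. Interactions make the summands dependent. For a trapped gas in the mean-field regime, Bo\ss mann and Petrat \cite{BP} nevertheless obtained the central limit theorem (CLT) together with weak Edgeworth corrections of every order. In that regime the expected number of particles outside the condensate stays bounded, the spectral gap stays open, and the ground state is close in norm to a quasi-free state.

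None of these features is expected to survive in the thermodynamic limit, where the density and the interaction are fixed and the volume grows. There, a positive fraction of the particles leaves the condensate, phonons close the gap, and correlations decay slowly. The purpose of this paper is to prove the CLT in this limit, for the Bose--Hubbard Hamiltonian
\begin{equation}\label{H}
H=-\sum_{(x,y)}a_x^*a_y+\cU(n),\qquad \cU(n)=\frac U2\sum_{x\in\Lambda}(n_x-\rho_x)^2 .
\end{equation}
The sum $\sum_{(x,y)}$ always runs over ordered pairs of neighbours in $\Z^d$ of which at least one lies in $\Lambda$. We impose the boundary condition
\begin{equation}\label{bc}
a_x=a_x^*=\sqrt\rho\qquad(x\notin\Lambda).
\end{equation}
It fixes the phase of the condensate, as the plus boundary condition fixes the direction of a ferromagnet. There is no symmetry-breaking field in the bulk. The numbers $\rho_x$ encode the chemical potential and an external potential. From now on, $\Psi$ is the unique ground state of $H$, and
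\[
V=|\Lambda|,\qquad N=\lr{\cN}.
\]

\subsection{Assumptions}

\begin{assumption}\label{ass}
Let $d\ge2$, $\rho>0$, $\rho\le\rho_x\le2\rho$ for all $x\in\Lambda$, and
\[
C_0/\rho\le U\le\rho/C_0 ,
\]
where $C_0$ is a sufficiently large constant depending only on $d$.
\end{assumption}

Every $U>0$ is allowed once $\rho$ is large. So is the mean-field scaling $U=g/\rho$ with $g\ge C_0$ and $\rho$ large. The upper bound has the natural order, because a Mott insulator is expected at integer filling when $U\gg\rho$ \cite{FWGF}. The shape of $\Lambda$ is arbitrary.

Constants $C,c>0$ may depend on $d,U,\rho$ and on the range $R$ below. They never depend on $\Lambda$, $(\rho_x)$ or $B$. Assumption~\ref{ass} implies $cV\le N\le CV$, see \eqref{density}.

\subsection{Main results}

We say that $B$ has range $R$ if $B_{xy}=0$ for $|x-y|>R$, where $|\cdot|$ is the $\ell^1$ norm. Examples are densities, currents and the kinetic energy. Set
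\[
\cB=\frac{\dG(B)-\lr{\dG(B)}}{\sqrt N},\qquad\sigma^2=\Var[\cB].
\]

\begin{theorem}\label{thm:clt}
Let Assumption~\ref{ass} hold. There is $\gamma=\gamma(d)>0$ such that, for every self-adjoint $B$ of range $R$ with $\norm B_{\rm op}\le1$, the following holds.
\begin{enumerate}
\item[(a)] We have $\sigma\le C$ and $|\lr{e^{is\cB}}-e^{-\sigma^2s^2/2}|\le C(1+|s|^3)N^{-\gamma}$ for $s\in\R$. If $\sigma>0$, then
\[
\sup_{t\in\R}\bigg|\P(\cB\le t)-\int_{-\infty}^t\frac{e^{-x^2/(2\sigma^2)}}{\sqrt{2\pi\sigma^2}}\,dx\bigg|\le\frac C\sigma\,N^{-\gamma}.
\]
\item[(b)] If $B$ is multiplication by $f:\Lambda\to\R$, extended by zero to $\Z^d$, then
\[
c\norm{\nabla f}_2^2\le\Var[\dG(B)]\le C\norm f_2\norm{\nabla f}_2 .
\]
\end{enumerate}
\end{theorem}

The second result concerns the number of particles in the constant orbital,
\[
\cN_0=\frac1V\sum_{x,y\in\Lambda}a_x^*a_y ,
\]
a one-body observable whose range is the size of the system.

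\begin{theorem}\label{thm:cond}
Let Assumption~\ref{ass} hold and let $d\ge3$. Then $\lr{\cN_0}\ge cN$, and there is $\sigma_0\in[c,C]$, given by \eqref{sigma0}, such that
\[
\sup_{t\in\R}\bigg|\P\Big(\frac{\cN_0-\lr{\cN_0}}{\sqrt N}\le t\Big)-\int_{-\infty}^t\frac{e^{-x^2/(2\sigma_0^2)}}{\sqrt{2\pi\sigma_0^2}}\,dx\bigg|\le CN^{-\gamma}.
\]
\end{theorem}

Both theorems come from an exact identity, whose simplest consequence is the next inequality. Let $E_0$ be the ground state energy and $K=H-E_0$. For $n\in\N_0^\Lambda$, let $n+e_x$ be the configuration with one more particle at $x$. With $\Omega$ the vacuum, put
\begin{equation}\label{psi}
\psi(n)=\rho^{-|n|/2}\Big\langle\Omega,\prod_{x\in\Lambda}a_x^{n_x}\Psi\Big\rangle,\qquad
\alpha_x(n)=\frac{\psi(n+e_x)^2}{\psi(n)\,\psi(n+2e_x)} .
\end{equation}

\begin{theorem}\label{thm:BL}
Let $U,\rho>0$ and $\rho_x\in\R$ be arbitrary. Let $G$ be a bounded real function of the occupation numbers with $\lr G=0$, and let $D_xG(n)=G(n+e_x)-G(n)$. Then
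\[
\lr{G\Psi,K^{-1}G\Psi}\le\frac1{2U}\sum_{x\in\Lambda}\big\langle\alpha_x\,(D_xG)^2\big\rangle .
\]
\end{theorem}

\begin{remark}
By Theorem~\ref{thm:clt}b, $\sigma\ge c$ whenever $\norm{\nabla f}_2^2\ge cV$, for instance for a density wave of fixed wavelength in a cube. In contrast, the number of particles in $S\subset\Lambda$ has variance at most $C(|S|\,|\partial S|)^{1/2}$. In particular $\Var[\cN]=o(N)$ on cubes. The fluctuations in Theorem~\ref{thm:cond} are therefore not caused by particle exchange through the boundary, and the depletion $\cN-\cN_0$ has the same Gaussian approximation on cubes. Bogoliubov theory predicts the order $\sqrt N$ at zero temperature \cite{GPS}.
\end{remark}

\begin{remark}
The exponent $\gamma$ is small, and we obtain no Edgeworth corrections. The variances are defined through the exact ground state and are not computed in closed form. The proof uses the on-site form of the interaction and the boundary condition \eqref{bc}. It does not cover the continuum gas or the canonical ensemble.
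\end{remark}

Earlier CLTs for interacting condensates concern scaling limits: the mean-field dynamics \cite{BKS}, the mean-field ground state \cite{BP} and the Gross--Pitaevskii ground state \cite{RS}. Particle statistics of thermal mean-field gases are studied in \cite{DNN,DNR}, and a CLT for the depletion of quasi-free states is proved in \cite{CRT}. In the thermodynamic limit, condensation was proved for hard-core lattice bosons at half filling in \cite{KLS}. The recent preprints \cite{OA1,OA2} establish condensation and the leading term of the mean depletion for the dilute continuum gas. These results concern expectation values. General CLTs for quantum lattice systems, such as \cite{GV,CBGAS}, assume decay of correlations at a rate that is not available in a condensed phase; see \cite{MV} for a discussion. As far as we know, Theorems~\ref{thm:clt} and~\ref{thm:cond} are the first CLTs for a condensed Bose gas with a fixed short-range interaction at fixed density.

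The proof borrows several ideas. The Lee--Yang property is an application of the theory of stability preservers \cite{LS,BB,BBL}. The way we use it is modelled on Lorentzian polynomials \cite{BH}, on the Bochner method for the Alexandrov--Fenchel inequality \cite{SvH} and on G\"uler's self-concordance bound \cite{Gu}. Theorem~\ref{thm:BL} is an analogue of the variance inequality of \cite{BL}. To bound $\alpha_x$ we take a second moment over the unpredictable paths of \cite{BPP}. This method was used for long-range order in \cite{AMMSS,GS} and for condensation in \cite{OA1}. The last step combines frequency filters as in \cite{HK} with Tikhomirov's differential equation for the characteristic function \cite{Ti}.

Section~\ref{sec:framework} sets up the notation and states the results that we quote. Section~\ref{sec:prob} introduces the probabilistic objects, and Section~\ref{sec:proofs} contains the proofs.

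\section{Many-body framework}\label{sec:framework}

\subsection{Occupation numbers}

We represent every vector by a function on $\N_0^\Lambda$ as in \eqref{psi}. The Fock space becomes $\ell^2(\N_0^\Lambda,\mu)$ with $\mu(n)=\rho^{|n|}/\prod_xn_x!$. For $x\notin\Lambda$ we set $e_x=0$ and $n_x=\rho$. Then, for all $x,y\in\Z^d$,
\[
(a_x^*a_y\phi)(n)=n_x\,\phi(n^{xy}),\qquad n^{xy}=n-e_x+e_y .
\]
The operator $H$ has compact resolvent, and $H^j$ has the domain of $\cN^{2j}$. By the Perron--Frobenius theorem the ground state is unique and $\psi>0$. The eigenvalue equation reads
\begin{equation}\label{ev}
\sum_{(x,y)}n_x\psi(n^{xy})=(\cU(n)-E_0)\psi(n).
\end{equation}
Define
\[
g_x(n)=\psi(n+e_x)/\psi(n).
\]
Applying \eqref{ev} along a path from $x$ to the exterior shows that, for fixed $\Lambda$, the functions $g_x^{\pm1}$ grow at most polynomially in $|n|$. We use this only to ensure that sums converge.

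Let $\bar\Lambda=\Lambda\cup\{\star\}$, where $\star$ stands for any exterior site. We write $\bx\in\R^{\bar\Lambda}$ for the coordinate vector of a site $x$, and $\star$ for that of the exterior. For $\xi\in\R^{\bar\Lambda}$ let $\partial_\xi\phi(n)=\sum_{x\in\bar\Lambda}\xi_x\phi(n+e_x)$, so that $\partial_\star$ is the identity. Define the symmetric forms
\[
M_n(\xi,\xi')=\partial_\xi\partial_{\xi'}\psi(n),\qquad
T_n(\xi,\xi',\xi'')=\partial_\xi\partial_{\xi'}\partial_{\xi''}\psi(n).
\]
They satisfy $T_n(\cdot,\cdot,\bx)=M_{n+e_x}$ and $T_n(\cdot,\cdot,\star)=M_n$. We also use the quadratic form
\[
\beta_n(\xi)=\frac{M_n(\xi,\star)^2}{\psi(n)^2}-\frac{M_n(\xi,\xi)}{\psi(n)},
\]
which does not depend on $\xi_\star$. Let
$h_n\xi=\sum_{x\in\Lambda}\xi_x\big[U(n_x+\frac12-\rho_x)\bx-\sum_{y\sim x}\by\big]$.
Writing out $H$ at $n+e_x$ and at $n+e_x+e_y$ gives
\begin{align}
\partial_\xi K\phi(n)&=K\partial_\xi\phi(n)+\partial_{h_n\xi}\phi(n),\label{comm1}\\
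0&=K\partial_\xi^2\psi(n)+2M_n(h_n\xi,\xi)+U\sum_{x\in\Lambda}\xi_x^2\,\psi(n+2e_x).\label{comm2}
\end{align}

\subsection{Stable polynomials}\label{sec:stable}

A polynomial is called stable if it is zero or does not vanish when all its variables lie in the open upper half-plane. Stability is preserved by derivatives and by limits of bounded degree. We need two further facts.
\begin{enumerate}
\item[(S1)] The homogenization of a stable polynomial with non-negative coefficients is stable \cite[Theorem~4.5]{BBL}.
\item[(S2)] For $t>0$, multiplying the coefficient of each monomial $u^n$ by $e^{-tn_x^2}$ preserves stability.
\end{enumerate}
To see (S2), recall from \cite[Theorem~1.1]{BB} that a linear map on polynomials of degree at most $m$ in each variable preserves stability if it maps $\prod_y(u_y+w_y)^m$ to a stable polynomial in $(u,w)$. This holds here because, by Laguerre's theorem, $\sum_j\binom mje^{-tj^2}u^j$ has only negative zeros.

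\subsection{Lieb--Robinson bound}

Let $H'$ be a nearest-neighbour Hamiltonian on a finite subset of $\Z^d$ whose terms have norm at most $J$. For bounded local operators $X,Y$, we have \cite{LR,HK}
\begin{equation}\label{LR}
\norm{[e^{itH'}Xe^{-itH'},Y]}\le C\norm X\norm Y\,|\mathrm{supp}\,X|\;e^{CJ|t|-\mathrm{dist}(\mathrm{supp}X,\,\mathrm{supp}Y)},
\end{equation}
with $C$ depending only on $d$.

\section{Probabilistic picture}\label{sec:prob}

\subsection{The ground state chain}

The occupation numbers have the law $\pi=\mu\psi^2$. We write $\E$ and $\norm\cdot_q$ for the expectation and the $L^q$ norms under $\pi$. By definition,
\begin{equation}\label{mecke}
\E[n_xF(n)]=\rho\,\E[g_x^2\,F(n+e_x)] .
\end{equation}
Let $L=\psi^{-1}K\psi$ and $\cA_{xy}=\psi^{-1}a_x^*a_y\psi$. Then $-L$ generates a reversible Markov chain, in which a particle jumps from $x$ to a neighbour $y$ at rate $n_x\psi(n^{xy})/\psi(n)$. The kernel of these jumps is $\cA_{xy}$, and the Dirichlet form is
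\begin{equation}\label{dirichlet}
\cD(F)=\frac\rho2\sum_{(x,y)}\E\big[g_xg_y\,|D_xF-D_yF|^2\big].
\end{equation}
The chain is irreducible, and its total jump rate $\cU-E_0$ is $\pi$-integrable. It is therefore non-explosive and recurrent.

\subsection{Unpredictable paths}

By \cite[Theorem~1.1a]{BPP}, for every $a<1$ there is a process $(S_j)_{j\ge0}$ on $\Z$ with steps $\pm1$ such that
\begin{equation}\label{BPP}
\mathbf P(S_{j+k}=y\mid S_0,\dots,S_j)\le C_a\,k^{-a}\qquad(j\ge0,\ k\ge1,\ y\in\Z).
\end{equation}
We will steer labelled particles of the ground state chain along such paths.

\subsection{Fluctuations without a gap}

For an observable $A$, put $\tilde A=A-\lr A$ and
\[
m_j(A)=\lr{\tilde A\Psi,K^j\tilde A\Psi}\qquad(j\ge-1).
\]
Thus $m_0$ is the variance and $2m_{-1}$ is the static susceptibility. For self-adjoint $A$,
\begin{equation}\label{sumrules}
m_1(A)=\tfrac12\lr{[A,[H,A]]},\qquad m_3(A)=m_1(i[H,A]),\qquad
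\frac{m_1^{3/2}}{m_3^{1/2}}\le m_0\le\sqrt{m_1m_{-1}} ,
\end{equation}
where the inequalities are H\"older's. Excitations of energy below $\omega$ contribute at most $\omega\,m_{-1}$ to the variance. They are thus negligible if $m_{-1}$ is not much larger than $V$. The rest of $A$ will be written as a sum of quasi-local creation and annihilation operators whose commutator is nearly a number, and this forces a Gaussian law.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

\begin{lem}\label{lem:LY}
Let $U,\rho>0$ and $\rho_x\in\R$ be arbitrary, let $k\in\N_0^\Lambda$ and $x,y,z\in\bar\Lambda$.
\begin{enumerate}
\item[(a)] $M_k(\xi,\xi)M_k(\bx,\bx)\le M_k(\xi,\bx)^2$ for all $\xi\in\R^{\bar\Lambda}$. In particular $\beta_k\ge0$ and $\alpha_x\ge1$.
\item[(b)] If $T_k(\eta,\bx,\by)=0$, then $s=-T_k(\eta,\eta,\by)/\psi(k)\ge0$ and
\[
M_k(\eta,\bz)^2/\psi(k)^2+\beta_k(\eta)\le C\Theta^{15}s .
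\]
Here $\Theta$ is the largest of the numbers $(\psi(k+e_u+e_v+e_w)/\psi(k))^{\pm1}$ with $u,v,w\in\{x,y,z,\star\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Associate with a vector $\phi$ the entire function $F_\phi(u)=\sum_n\phi(n)\prod_xu_x^{n_x}/n_x!$. Norm convergence of $\phi$ implies locally uniform convergence of $F_\phi$. Let $\mathcal P$ be the class of locally uniform limits of stable polynomials with non-negative coefficients.

Write $H=H_1+H_2$ with $H_2=\cU-(2d+1)\cN$. Both parts are bounded below. On entire functions $H_1$ is a first-order differential operator, and $e^{-tH_1}$ maps $F(u)$ to $c\,e^{v\cdot u}F(Pu+v')$. Here $c>0$, the vectors $v,v'$ and the matrix $P$ are non-negative, and $P$ has positive diagonal. This map preserves $\mathcal P$. So does $e^{-tH_2}$, by (S2) and a rescaling of the variables. By the Trotter formula $e^{-tH}\Omega$ corresponds to an element of $\mathcal P$. Normalizing and letting $t\to\infty$ gives $F_\psi\in\mathcal P$.

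Approximate $\partial_u^kF_\psi$ by stable polynomials $F$ with non-negative coefficients. By (S1),
$\frac1{m!}\partial_{u_\star}^{m-3}\big[u_\star^mF(mu/u_\star)\big]$ is stable for large $m$. Letting $m\to\infty$ and then $F\to\partial_u^kF_\psi$, we find that the cubic $\xi\mapsto T_k(\xi,\xi,\xi)$ is stable. Write $T=T_k$. Since $T(\by,\by,\by)>0$, it follows that
\[
T(\xi+t\by,\xi+t\by,\xi+t\by)=T(\by,\by,\by)\prod_{i=1}^3(t+\lambda_i(\xi))
\]
with real $\lambda_i(\xi)$, which are non-negative when $\xi\ge0$.

(a) For $y=\star$, the inequality $(\sum\lambda_i)^2\ge3\sum_{i<j}\lambda_i\lambda_j$ says that $\beta_k\ge0$. Thus $M_k$ is non-positive on a hyperplane. It is then not positive definite on the span of $\xi$ and $\bx$, if these are independent, and (a) follows.

(b) The expression
\[
|\xi|_y^2:=\sum_i\lambda_i(\xi)^2=9\,\frac{T(\xi,\by,\by)^2}{T(\by,\by,\by)^2}-6\,\frac{T(\xi,\xi,\by)}{T(\by,\by,\by)}
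\]
is a non-negative quadratic form, and $|T(\xi,\xi,\xi)|\le T(\by,\by,\by)|\xi|_y^3$. By polarization,
\begin{equation}\label{trilinear}
|T(\xi,\xi',\xi'')|\le C\,T(\by,\by,\by)\,|\xi|_y|\xi'|_y|\xi''|_y .
\end{equation}
By (a), the form $M_{k+e_y}=T(\cdot,\cdot,\by)$ is non-positive on the orthogonal complement of $\bx$, which contains $\eta$. Hence $s\ge0$. Cauchy--Schwarz on this complement, applied to $\eta$ and the projection of $\by$, gives
\[
T(\eta,\by,\by)^2\le s\,\psi(k)\,T(\bx,\by,\by)^2/T(\bx,\bx,\by).
\]
Thus $|\eta|_y^2\le15\Theta^5s$. Also $|\bz|_y\le\sum_i\lambda_i(\bz)\le3\Theta^2$, and likewise for $\star$. Now apply \eqref{trilinear} to $T(\eta,\bz,\star)$, $T(\eta,\star,\star)$ and $T(\eta,\eta,\star)$.
\end{proof}

From now on Assumption~\ref{ass} is in force, except in the proof of Theorem~\ref{thm:BL}. It implies $\rho\ge C_0$.

\begin{lem}\label{lem:local}
\begin{enumerate}
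\item[(a)] For $x\in\Lambda$, $y\sim x$ and $0<\delta\le\frac12$, with constants depending only on $d$,
\[
n_x\le K+C\rho,\qquad K+\delta(a_x^*a_y+a_y^*a_x)\ge c\,\delta\rho-CU .
\]
\item[(b)] $\norm{n_x^j\Phi}\le C_j\norm{(K+1)^{j+1}\Phi}$ for all $j\in\N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $H'$ be of the form \eqref{H}, but with symmetric hopping coefficients in $[\frac12,1]$ and with $\rho_x\in[\rho,3\rho]$. Let $\Phi>0$ be its ground state, $E'$ its energy and $\lr\cdot'$ the expectation in $\Phi$. The trial vector $a_x\Phi$ gives
\[
U\lr{n_x(n_x-\tfrac12-\rho_x)}'\le\sum_{y\sim x}\lr{a_x^*a_y}'\le2d\max_{y\in\Z^d}\lr{n_y}' .
\]
Evaluating at a maximizing site shows that the maximum is at most $C\rho$. Next, shift the coefficients of $\Phi$ in the orthonormal occupation basis from $n$ to $n+e_x$. This preserves the norm and does not increase the hopping energy, so $\lr{n_x+\frac12-\rho_x}'\ge0$. Together these bounds give
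\begin{equation}\label{density}
\rho-\tfrac12\le\lr{n_x}'\le C\rho,\qquad\lr{(n_x-\rho_x)^2}'\le C\rho(1+U^{-1})\le C\rho^2/C_0 .
\end{equation}
Up to a constant, $H-n_x$ is such an $H'$. Using its ground state as a trial vector for $H$ gives the first inequality.

For the second, let $X=a_x^*a_y+a_y^*a_x$, $H'=H+\delta X$ and $\Phi_1=(\rho+X)\Phi$. Positivity of $\Phi$ and \eqref{density} give $\rho^2\le\norm{\Phi_1}^2\le C\rho^2$ and
\begin{gather*}
\lr{\Phi_1,X\Phi_1}\ge2\rho\lr{X^2}'\ge2\rho\lr{n_xn_y}'\ge\rho^3,\\
\lr{\Phi_1,(H'-E')\Phi_1}=\tfrac12\lr{[X,[H',X]]}'\le C(\rho+U\rho^2).
\end{gather*}
Now $\lr{\Phi_1,K\Phi_1}\ge0$ yields $E'-E_0\ge c\delta\rho-CU$.

(b) By (a), $\cM=1+\sum_{y\in\Lambda}2^{-|x-y|}n_y\le C(K+1)$. Let $c_j=\norm{\cM^j\id(K\le E)}$ for $j\in\frac12\N_0$. A hop near $y$ changes $\cM$ by at most $C2^{-|x-y|}$, so $\pm[\cM^j,[K,\cM^j]]\le C_j\cM^{2j}$. For normalized $\Phi$ in the range of $\id(K\le E)$, it follows that
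\[
\lr{\cM^j\Phi,K\cM^j\Phi}=\mathrm{Re}\lr{\cM^j\Phi,\cM^jK\Phi}+\tfrac12\lr{\Phi,[\cM^j,[K,\cM^j]]\Phi}\le(E+C_j)c_j^2 .
\]
Hence $c_{j+1/2}^2\le C_j(E+1)c_j^2$ and $c_j\le C_j(E+1)^j$. A dyadic decomposition in energy gives (b).
\end{proof}

A \emph{local polynomial} at $x$ is a polynomial of bounded degree, with bounded coefficients, in the operators $a_y,a_y^*$ within a bounded distance of $x$. By Lemma~\ref{lem:local}b its moments in $\Psi$ are bounded. If $A=\sum_xf_xX_x$ is self-adjoint and the $X_x$ are local polynomials, then \eqref{sumrules} gives
\begin{equation}\label{m1}
m_1(A)+m_2(A)+m_3(A)\le C\sum_x|f_x|^2 .
\end{equation}

A \emph{one-body term} $b_x$ is a self-adjoint linear combination, with bounded coefficients, of $1$, $a_y$, $a_y^*$ and $a_y^*a_z$ for $|y-x|,|z-x|\le R$, such that $\lr{b_x}=0$. Put $b_x(t)=e^{itK}b_xe^{-itK}$. We call a family of vectors $\Phi$ \emph{regular} if $\norm{K^j\Phi}\le C_j$ for all $j\ge0$. We write $\cO(\tau^{-\infty})$ for an error that is $\cO(\tau^{-j})$ for every $j$.

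\begin{lem}\label{lem:trunc}
Fix $j_0$ and let $\tau$ be large. Let $S\subset\Lambda$ satisfy $|S|\le\tau^{j_0}$ and contain all sites of $\Lambda$ within distance $2\tau^5$ of $x$. Let $P=\prod_{y\in S}\id(n_y\le\tau)$. For regular $\Phi$, the vectors
\[
P\Phi-\Phi,\qquad PKP\Phi-K\Phi,\qquad Pb_xP\Phi-b_x\Phi
\]
are $\cO(\tau^{-\infty})$. For $|t|\le\tau^2$ there is a self-adjoint operator $b_x^t$ on $\mathrm{Ran}\,P$, of norm at most $C\tau$ and supported within distance $\tau^5$ of $x$, such that $b_x^tP\Phi=b_x(t)\Phi+\cO(\tau^{-\infty})$ for all regular $\Phi$.
\end{lem}

\begin{proof}
Regularity is preserved by $K$ and $e^{itK}$. It is also preserved by $b_x$, because iterated commutators of $K$ with $b_x$ are local polynomials. By Lemma~\ref{lem:local}b and Chebyshev's inequality, $X(1-P)\Phi=\cO(\tau^{-\infty})$ for every local polynomial $X$. Only the hopping terms that touch $S$ contribute to $PK(1-P)$. This proves the first three estimates.

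By Duhamel's formula we may therefore replace $K$ and $b_x$ by $PKP$ and $Pb_xP$ in $b_x(t)\Phi$. Let $b_x^t$ be the evolution of $Pb_xP$ under those terms of $PHP$ that are supported within distance $\tau^5$ of $x$. These terms, and those crossing the boundary of this ball, have norm at most $C\tau^2$. By Duhamel's formula and \eqref{LR}, the two evolutions differ by $\cO(e^{-c\tau^5})$ in norm.
\end{proof}

Taking $\tau=|x-y|^{1/6}$ and $S=\{z\in\Lambda:|z-x|\le2|x-y|\}$, we obtain
\begin{equation}\label{cone}
\lr{[b_x(t),b_y]}=\cO(|x-y|^{-\infty})\qquad\text{for }|t|\le|x-y|^{1/3}.
\end{equation}

\subsection{Strategy of proof}

Fix
\[
\theta=\frac1{2400\,d},\qquad\varepsilon=\frac\theta2 .
\]
The first step is a strong form of condensation: inserting a few particles changes $\psi$ by a factor whose moments are bounded uniformly in the volume.

\begin{proposition}\label{prop:cond}
Let $q<\infty$. If $C_0$ is large enough, depending on $d$ and $q$, then:
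\begin{enumerate}
\item[(a)] The function $\psi(n+e_x+e_y+e_z)/\psi(n)$ and its reciprocal have $L^q$ norm at most $C$, for all $x,y,z\in\bar\Lambda$.
\item[(b)] For $v\in\R^{\bar\Lambda}$, $\ \norm{\beta_n(v)}_{3/2}\le C\sum_{x,y\in\Lambda}|v_xv_y|\,(1+|x-y|)^{1-d+\varepsilon}$.
\item[(c)] $\norm{\cA_{xy}1}_5\le C$ and $\norm{\cA_{xy}F}_3\le C\norm F_5$ for all $x,y\in\bar\Lambda$.
\end{enumerate}
\end{proposition}

Part (a) is used below in finitely many H\"older inequalities, all with numerical exponents that do not depend on $R$. We fix one $q$ that is large enough for all of them, and this fixes $C_0$.

The second step bounds the susceptibility. For $S\subset\Lambda$ let $Q_S=\sum_{x\in S}(a_x+a_x^*)$.

\begin{proposition}\label{prop:susc}
\begin{enumerate}
\item[(a)] If $B$ is self-adjoint and has range $R$, then $m_{-1}(\dG(B))\le C\norm B_{\rm HS}^2$.
\item[(b)] If $d\ge3$, then $m_{-1}(Q_S)\le C|S|^{1+\varepsilon}$.
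\item[(c)] Let $\Pi=\id(0<K\le V^{-9/10})$. Then $\norm{\Pi G\Psi}\le CV^{-1/48}\norm G_3$ for every function $G$ of the occupation numbers.
\end{enumerate}
\end{proposition}

The third step turns these bounds into a CLT.

\begin{proposition}\label{prop:clt}
Let $A=\sum_{x\in\Lambda}b_x$ be a sum of one-body terms with $m_{-1}(A)\le CV^{1+\varepsilon}$. Then
\[
\Big|\lr{e^{isA/\sqrt V}}-e^{-s^2m_0(A)/(2V)}\Big|\le C(1+|s|^3)V^{-\theta/4}\qquad(s\in\R).
\]
\end{proposition}

Finally, $\cN_0$ fluctuates like a multiple of $Q_\Lambda$, whose variance is extensive.

\begin{proposition}\label{prop:var}
If $d\ge3$, then $cV\le m_0(Q_\Lambda)\le CV$.
\end{proposition}

\subsection{Proofs of the propositions}

\subsubsection{Proof of Proposition \ref{prop:cond}}

Let $p\ge1$. In Steps 1 to 4, constants depend only on $d$ and $p$. We will choose $\mathsf b\ge2$ large, then $\delta$ small, and then $C_0$ large. Put $\lambda=\delta\rho$ and $\nu=\lambda/\mathsf b^2$.

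\medskip\noindent\textbf{Step 1: one labelled particle.}
A \emph{guide} is a process $z_t$ in $\Z^d$ whose coordinates move as independent copies of \eqref{BPP}, with $a=1-\varepsilon/d$, at the times of independent Poisson processes of rate $\nu$. We include the list of past steps in its state. It is then a Markov chain, and from any state
\begin{equation}\label{guide}
\mathbf P(z_t=y)\le C(1+\nu t)^{-d+\varepsilon}.
\end{equation}

Run the ground state chain and label one particle. Give it a guide that starts at the same site and is independent of the chain. Write $n=k+e_x$, where $x$ is the position of the label, and call $k$ the background. If $x$ differs from the position $z$ of the guide, let $x^+$ be a neighbour of $x$ that is closer to $z$, chosen by a fixed rule. For $y\sim x$ set
\[
\kappa_y=\begin{cases}1&\text{if }k_x=0,\\ \delta(k_x+1)\,\id(x\ne z,\ y=x^+)&\text{if }k_x\ge1.\end{cases}
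\]
At a jump from $x$ to $y$, the label moves with probability $\kappa_y/(k_x+1)$, and otherwise a background particle moves. The label is removed when it leaves $\Lambda$. This happens almost surely, because the chain visits $n=0$.

By \eqref{ev}, a path $(k_s)_{s\le t}$ of the unlabelled chain has the density
\[
\frac{\psi(k_t)}{\psi(k_0)}\;e^{-\int_0^t(\cU(k_s)-E_0)ds}\prod_{\text{jumps }u\to y}k_u ,
\]
where $k_u$ is evaluated just before the jump. In the density of the labelled chain, $\psi$ and $\cU$ are evaluated at $k+e_x$, and each jump of the label contributes $\kappa_y$. Each background jump from the site of the label carries the extra factor $J_y=(k_x+1-\kappa_y)/k_x$.

Given a background path, let $Z_x$ be the integral of
\[
\prod\kappa_y\;\prod J_y\;\exp\Big(-\int\big[\cU(k_s+e_{x_s})-\cU(k_s)\big]ds\Big)
\]
over all paths of the label from $x$ to the exterior, averaged over the guide. The labelled chain has total mass one, so
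\begin{equation}\label{first}
\mathbf E_k[Z_x]=g_x(k),
\end{equation}
where $\mathbf E_k$ refers to the unlabelled chain started at $k$.

\medskip\noindent\textbf{Step 2: two labelled particles.}
Now label two particles of the ground state chain, $n=k+e_x+e_{x'}$, with independent guides $z,z'$. If $x\ne x'$, each label follows the rule above. If $x=x'$, a jump from $x$ to $y$ is made by the first label, the second label or the background, with probabilities proportional to $\kappa_y$, $\kappa_y'$ and $k_xJ_yJ_y'$. The last weight is zero if $k_x=0$. The three weights add up to $\omega n_x$, where $\omega=1$ if $k_x=0$, and otherwise
\begin{equation}\label{omega}
\omega=1+\frac{(1-\kappa_y)(1-\kappa_y')}{k_x(k_x+2)},\qquad|\omega-1|\le\min\Big\{\frac13,\ 2\delta^2+\frac1{n_x}\Big\}.
\end{equation}
In all cases, a label at $x$ follows a jump to $x^+$ with probability between $\delta/2$ and $2\delta+1/n_x$. It follows any other jump with probability at most $1/n_x$.

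We have $\cU(k+e_x)+\cU(k+e_{x'})-\cU(k)=\cU(n)-U\id(x=x'\in\Lambda)$. Comparing densities as in Step 1 gives
\begin{equation}\label{second}
\mathbf E_k[Z_xZ_{x'}]=\frac{\psi(k+e_x+e_{x'})}{\psi(k)}\,\mathbf E[W],\qquad
W=e^{U\int\id(x_s=x_s'\in\Lambda)ds}\prod\omega .
\end{equation}
Here $\mathbf E$ refers to the chain with two labels, and the product runs over the jumps from a site that carries both labels.

Let $\bar W$ be obtained from $W$ by replacing each $\omega$ by $1+|\omega-1|$. Put $u_{xx'}(n)=\mathbf E[\bar W^p]-1$, as a function of the initial configuration $n=k+e_x+e_{x'}$. We have $(\mathbf E W)^p\le\mathbf E\bar W^p$ and $|W-1|\le\bar W^p-1$. Jensen's inequality for $\sum_xv_xZ_x$, together with \eqref{first} and \eqref{second}, therefore gives
\begin{equation}\label{ubounds}
\alpha_x(k)^p\le1+u_{xx}(k+2e_x),\qquad
\beta_k(v)\le\sum_{x,y\in\Lambda}|v_xv_y|\,\frac{(\psi u_{xy})(k+e_x+e_y)}{\psi(k)} .
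\end{equation}
In Steps 3 and 4 we prove
\begin{equation}\label{udecay}
\norm{u_{xy}}_2\le C(1+|x-y|)^{1-d+\varepsilon}.
\end{equation}

\medskip\noindent\textbf{Step 3: resolvent bounds.}
Let $\norm F_*=\sup_y\norm{(1+n_y/\rho)^{1/2}F}_2$, and let $\mathsf R$ be one of the operators
\[
\mathsf R_0=(L+\lambda)^{-1},\qquad\mathsf R_{xy}=(L+\tfrac\delta2\cA_{xy})^{-1}.
\]
The second is the Green kernel of the chain that is killed with probability $\delta/2$ at each jump from $x$ to $y$. If $U\le c\lambda$, Lemma~\ref{lem:local}a gives
\[
\mathrm{Re}\lr{F,\mathsf R^{-1}F}\ge\tfrac12\cD(F)+c\lambda\norm F_2^2\ge c\lambda\norm F_*^2 .
\]
Also $|\lr{F',\cA_{uv}F}|\le\norm{\sqrt{n_u}F'}_2\norm{\sqrt{n_v}F}_2$. The operator norms for $\norm\cdot_*$ thus satisfy
\begin{equation}\label{res}
\norm{\mathsf R}\le C/\lambda,\qquad\norm{\mathsf R\cA_{uv}}\le C/\delta,\qquad\norm{\mathsf R\,n_u^{-1}\cA_{uv}}\le C/(\delta\sqrt\rho).
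\end{equation}
The first inequality of Lemma~\ref{lem:local}a also gives
\begin{equation}\label{smooth}
\norm{e^{-tL}F}_*\le C\big(1+(\rho t)^{-1/2}\big)\norm F_2 .
\end{equation}

\medskip\noindent\textbf{Step 4: iteration.}
Kill the chain with two labels when one of them leaves $\Lambda$. Let $\ell$ denote the state of the labels and guides, and put
\[
\Delta(\ell)=|x-z|+|x'-z'|,\qquad w(\ell)=\mathsf b^{\Delta(\ell)}\,2^{-|z-z'|}.
\]
We view a function of $(\ell,n)$ as a family $F_\ell(n)$, set to zero when $n$ does not contain the labelled particles. All kernels and functions in this step are non-negative, so we may replace them by larger ones.

Let $\cG$ be the Green kernel of this chain. Expanding the exponential and the product in $\bar W^p$ gives
\begin{equation}\label{series}
\mathbf E[\bar W^p]-1=\sum_{j\ge1}(\cG\cW)^j1 .
\end{equation}
The kernel $\cW$ vanishes unless $x=x'$. There it is $pU$ plus the kernel of the jumps from $x$, weighted by $(1+|\omega-1|)^p-1\le C(\delta^2+1/n_x)$.

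Let $\cG_\lambda$ be the Green kernel with additional killing at rate $\lambda$ on $\{\Delta=0\}$. Then
\[
\cG=\cG_\lambda+\cG\,\lambda\id(\Delta=0)\,\cG_\lambda,\qquad\cG_\lambda=\sum_{j\ge0}(\cR\cJ)^j\cR .
\]
Here $\cR$ is the part of $\cG_\lambda$ before the first change of $\ell$, and $\cJ$ contains the rates of these changes. If $\Delta=0$, then $\cR\le\mathsf R_0$ as kernels. Otherwise $\cR\le\mathsf R_{xx^+}$, for a label $x$ that is not at its guide.

The kernel $\cJ$ is bounded by a sum of three kinds of terms:
\begin{itemize}
\item moves with kernel $2\delta\cA_{xx^+}$, which divide $w$ by $\mathsf b$;
\item moves with kernel $n_x^{-1}\cA_{xy}$, which multiply $w$ by at most $\mathsf b$;
\item steps of the guides, of total rate $2d\nu$, which multiply $w$ by at most $2\mathsf b$.
\end{itemize}
If $\norm{F_\ell}_*\le w(\ell)$ for all $\ell$, then \eqref{res} gives
\[
\norm{(\cR\cJ F)_\ell}_*\le C\Big(\frac1{\mathsf b}+\frac{\mathsf b}{\delta\sqrt\rho}+\frac{\mathsf b\nu}\lambda\Big)w(\ell)\le\frac12w(\ell),
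\]
provided that $\mathsf b$ and then $\delta\sqrt\rho$ are large.

Now suppose that $\norm{F_\ell}_*\le1+w(\ell)$ for all $\ell$. When $x=x'$ we have $\Delta\ge|z-z'|$, so $w\ge1$. Hence \eqref{res} and the last estimate give
\[
\norm{(\cG_\lambda\cW F)_\ell}_*\le\epsilon_0\,w(\ell),\qquad\epsilon_0=C\mathsf b\Big(\frac U{\delta\rho}+\delta+\frac1{\delta\sqrt\rho}\Big).
\]
On $\{\Delta=0\}$ the guides determine $\ell$, and the guides are independent of the configuration $n$. We may therefore drop the condition that the labels are alive and at their guides, and use \eqref{smooth}:
\begin{align*}
\norm{(\cG\lambda\id(\Delta=0)\cG_\lambda\cW F)_\ell}_*
&\le C\epsilon_0\lambda\int_0^\infty\big(1+(\rho t)^{-1/2}\big)\,\mathbf E\big[2^{-|z_t-z_t'|}\big]dt\\
&\le C\mathsf b^2\epsilon_0\,(1+|z-z'|)^{1-d+\varepsilon}.
\end{align*}
Here we bounded the expectation by $C(1+\nu t)^{-d+\varepsilon}$, using \eqref{guide}, and also by $2^{-|z-z'|}e^{2d\nu t}$, counting the steps.

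Choose $\delta$ and then $C_0$ so that $\mathsf b^2\epsilon_0$ is small. Then $\cG\cW$ improves the bound $1+w$ to
\[
\tfrac12\big(w+(1+|z-z'|)^{1-d+\varepsilon}\big)\le\tfrac12(1+w).
\]
Since $\norm1_*\le C$, the series \eqref{series} converges. Evaluating it at $z=x$, $z'=x'$ gives \eqref{udecay}.

\medskip\noindent\textbf{Step 5: moments of $g_x$.}
Let $r>4$ and $x\in\Lambda$. Write $g=g_x(n)$ and $\hat g=g_x(n+e_x)$, so that $\alpha_x=g/\hat g$. Take $p=2+r(r+4)/2$ above. By \eqref{mecke}, \eqref{ubounds}, \eqref{udecay} and Cauchy--Schwarz,
\begin{equation}\label{gg}
\E\big[Y g^{p'+2}\hat g^{2-p'}\big]=\E\big[Yg^2\hat g^2\alpha_x^{p'}\big]\le C
\end{equation}
for $0\le p'\le p$ and every local polynomial $Y\ge0$ in the occupation numbers.

For $p'=2+r(r-4)/2$ and $\vartheta=(r-4)/(r-2)$ we have
$g^r=(g^2\hat g^r)^\vartheta(g^{p'+2}\hat g^{2-p'})^{1-\vartheta}$.
By \eqref{mecke}, $\rho\,\E[g^2\hat g^r/(n_x+1)]\le\E[g^r]$. H\"older's inequality and \eqref{gg} give $\E[g^r]\le C\,\E[g^r]^\vartheta$. Since $\E[g^r]$ is finite, it is at most $C$.

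For $\vartheta=(r+2)/(r+4)$ we have
$g^2\hat g^{-r}=(g^{-r})^\vartheta(g^{p+2}\hat g^{2-p})^{1-\vartheta}$.
With $Y=1+\sum_{y\sim x}n_y$, it follows that
\begin{equation}\label{neg}
\E[Y\id(n_x\ge1)g^{-r}]\le\rho\,\E[Yg^2\hat g^{-r}]\le C\,\E[g^{-r}]^\vartheta .
\end{equation}
It remains to treat $\{n_x=0\}$. By \eqref{comm1}, $Lg=\sum_{y\sim x}g_y-U(n_x+\frac12-\rho_x)g$, which is at least $g$ on this set. By convexity, $f=g^{-r/2}$ satisfies $Lf\le-f$ there. Put $f_j=f\id(n_x=j)$ and test with $f_0$:
\[
\norm{f_0}_2^2+\cD(f_0)\le\sum_{y\sim x}\lr{f_0,\cA_{yx}f_1}\le C\norm{f_0}_2\norm{\sqrt Yf_1}_2 .
\]
Together with \eqref{neg}, this gives $\E[g^{-r}]\le C\,\E[g^{-r}]^\vartheta$, so $\E[g^{-r}]\le C$.

\medskip\noindent\textbf{Step 6: conclusion.}
By Cauchy--Schwarz and \eqref{mecke},
\begin{equation}\label{shift}
\E|F(n+e_x)|\le C\,\E[n_x|F|^2]^{1/2}\le C\norm F_4 .
\end{equation}
The ratio in (a) equals $g_x(n)g_y(n+e_x)g_z(n+e_x+e_y)$, so (a) follows for $r$ large.

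By \eqref{mecke}, applied twice, the function $(\psi u_{xy})(n+e_x+e_y)/\psi(n)$ divided by $n_x+n_y+2$ has $L^2$ norm at most $C\norm{u_{xy}}_2$. Thus (b) follows from \eqref{ubounds}, \eqref{udecay} and H\"older's inequality. Finally,
\[
\norm{\cA_{xy}F}_3^3\le\rho\,\E\big[(n_x+1)^2g_x^{-1}g_y^3|F(n+e_y)|^3\big]\le C\,\E\big[g_y^2|F(n+e_y)|^4\big]^{3/4}\le C\norm F_5^3 ,
\]
and $\norm{\cA_{xy}1}_5^5\le\rho\,\E[(n_x+1)^4g_x^{-3}g_y^5]\le C$. \qed

\subsubsection{Proofs of Theorem \ref{thm:BL} and Proposition \ref{prop:susc}}

\noindent\textbf{Invertibility of $M_n$.}
In this paragraph, $C_n$ denotes a $\Lambda$-dependent bound that is polynomial in $|n|$. Let $\xi$ be a unit eigenvector of the matrix $M_n/\psi(n)$, with eigenvalue $t\in[-1,1]$. Since $M_{n^{xy}}(\xi,\bx)=M_n(\xi,\by)$, Lemma~\ref{lem:LY}a gives $M_{n^{xy}}(\xi,\xi)\le C_nt^2\psi(n)$. By \eqref{comm2},
\begin{align*}
U\sum_{x\in\Lambda}\xi_x^2\psi(n+2e_x)&=\sum_{(x,y)}n_xM_{n^{xy}}(\xi,\xi)-(\cU-E_0)M_n(\xi,\xi)-2M_n(h_n\xi,\xi)\\
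&\le C_n|t|\,\psi(n).
\end{align*}
Moreover $|\xi_\star+\sum_{x\in\Lambda}g_x\xi_x|\le|t|$. Hence $1\le C_n|t|$. Thus $M_n$ is invertible and $\norm{M_n^{-1}}\le C_n/\psi(n)$.

\medskip\noindent\textbf{The identity.}
Let $\phi$ be real and in the domain of every power of $\cN$. For each $n$, define $\xi^n\in\R^{\bar\Lambda}$ by
\begin{equation}\label{xi}
M_n(\xi^n,\by)=\phi(n+e_y)\qquad(y\in\bar\Lambda).
\end{equation}
Put $\zeta(n)=M_n(\xi^n,\xi^n)$ and $\eta_{xy}(k)=\xi^{k+e_x}-\xi^{k+e_y}$. The key observation is that
\begin{equation}\label{null}
T_k(\eta_{xy},\bx,\by)=\phi(k+e_x+e_y)-\phi(k+e_y+e_x)=0 .
\end{equation}
By Lemma~\ref{lem:LY}b, $s_{xy}(k):=-T_k(\eta_{xy},\eta_{xy},\by)/\psi(k)$ is therefore non-negative.

For a fixed vector $\xi$, the function $\zeta-2\partial_\xi\phi+\partial_\xi^2\psi$ has the value $M_{n'}(\xi-\xi^{n'},\xi-\xi^{n'})$ at $n'$. Apply $K$ to it, evaluate at $n$, and then set $\xi=\xi^n$. We use \eqref{comm1} and \eqref{comm2}. The terms containing $h_n$ cancel by \eqref{xi}, and we obtain
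\[
K\zeta(n)-2\,\partial_{\xi^n}K\phi(n)=U\sum_{x\in\Lambda}(\xi_x^n)^2\psi(n+2e_x)+\sum_{(x,y)}n_x\,(\psi s_{xy})(n-e_x).
\]
Multiply by $\mu\psi$ and sum over $n$. All sums converge absolutely by the bound on $M_n^{-1}$. The term $K\zeta$ drops out because $K\psi=0$. This gives
\begin{equation}\label{identity}
-2\sum_n\mu\psi\;\partial_{\xi^n}K\phi=\cS:=U\sum_{x\in\Lambda}\E\Big[\frac{(g_x\xi_x^n)^2}{\alpha_x}\Big]+\rho\sum_{(x,y)}\E[g_xs_{xy}] ,
\end{equation}
and every term of $\cS$ is non-negative.

\medskip\noindent\textbf{Proof of Theorem \ref{thm:BL}.}
Take $\phi=K^{-1}(G\psi)$. By \eqref{xi} with $y=\star$,
\[
\partial_{\xi^n}(G\psi)(n)=G\phi+\psi\sum_{x\in\Lambda}g_x\xi_x^nD_xG .
\]
Hence \eqref{identity} becomes
\[
\cS+2m_{-1}(G)=-2\sum_{x\in\Lambda}\E[g_x\xi_x^nD_xG]\le\cS+\frac1U\sum_{x\in\Lambda}\E[\alpha_x(D_xG)^2] .
\]
This proves the theorem. Assumption~\ref{ass} was not used. \qed

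\medskip\noindent\textbf{Proof of Proposition \ref{prop:susc}a.}
Let $A=\sum_{x,z\in\bar\Lambda}B_{xz}a_x^*a_z$ with $B$ real and symmetric, and take $\phi=K^{-1}\tilde A\psi$. For fixed $\xi$,
\[
\partial_\xi\tilde A\psi=\tilde A\phi+\tilde A(\partial_\xi\psi-\phi)+\psi\sum_{x\in\Lambda,\,z\in\bar\Lambda}\xi_xB_{xz}g_z .
\]
For $\xi=\xi^n$ and $n=k+e_x$, the function $\partial_\xi\psi-\phi$ vanishes at $n$ and equals $M_k(\eta_{xz},\bz)$ at $n^{xz}$. Thus \eqref{identity} becomes
\begin{equation}\label{identity2}
\cS+2m_{-1}(A)=-2\sum_{x,z\in\bar\Lambda}B_{xz}\Big(\id(x\in\Lambda)\,\E[\xi_x^ng_z]+\rho\,\E\Big[g_x\frac{M_n(\eta_{xz},\bz)}{\psi}\Big]\Big).
\end{equation}
Suppose that $B$ is supported on $\Lambda$ and has range $R$. Write $\eta_{xz}$ as the sum of the $\eta_e$ over the edges $e$ of a shortest path from $x$ to $z$. Edges outside $\Lambda$ contribute zero. By \eqref{null} and Lemma~\ref{lem:LY}b, $|M_n(\eta_e,\bz)|/\psi\le C\Theta^8s_e^{1/2}$. By Cauchy--Schwarz and Proposition~\ref{prop:cond}a, the right side of \eqref{identity2} is at most $C\norm B_{\rm HS}\,\cS^{1/2}$. This proves (a) for real $B$.

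The imaginary part $B'$ of a self-adjoint $B$ is antisymmetric. For real $F$, \eqref{mecke} gives
\[
\lr{F\Psi,\dG(B')\Psi}=\frac\rho2\sum_{x,z}B'_{xz}\,\E[g_xg_z(D_xF-D_zF)] .
\]
Telescoping along the same paths and using \eqref{dirichlet}, we bound this by $C\norm{B'}_{\rm HS}\cD(F)^{1/2}$. By duality, $m_{-1}(\dG(iB'))\le C\norm{B'}_{\rm HS}^2$.

\medskip\noindent\textbf{Proof of Proposition \ref{prop:susc}b.}
The operator $Q_S$ corresponds to $B_{x\star}=B_{\star x}=\rho^{-1/2}\id(x\in S)$ in \eqref{identity2}. The terms containing $\xi_x^n$ contribute at most $C|S|^{1/2}\cS^{1/2}$. By \eqref{null}, $M_n(\eta_{x\star},\bx)=0$. The remaining terms therefore equal
\[
-2\sqrt\rho\,\sum_{x\in S}\E\big[M_n(\eta_{x\star},\,g_x\!\star-\,\bx)/\psi\big].
\]
The function $y\mapsto\eta_{y\star}$ on $\Z^d$ vanishes outside $\Lambda$. Green's formula gives $\eta_{x\star}=\sum_e\iota_e^x\eta_e$, where $2\iota^x$ is the gradient of the Green function of $\Z^d$ with pole at $x$. It satisfies $|\iota_e^x|\le C(1+\mathrm{dist}(x,e))^{1-d}$ \cite[Section~1.5]{La}.

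Let $v_e=\sum_{x\in S}\iota_e^x(g_x\!\star-\,\bx)$. Then $M_n(v_e,\star)=0$, and the components of $v_e$ in $\Lambda$ do not depend on $n$. Since $\beta_n\ge0$,
\[
|M_n(\eta_e,v_e)|/\psi\le\beta_n(\eta_e)^{1/2}\beta_n(v_e)^{1/2}\le C\Theta^8s_e^{1/2}\beta_n(v_e)^{1/2}.
\]
H\"older's inequality and Proposition~\ref{prop:cond}a,b now give
\[
m_{-1}(Q_S)\le C|S|+C\sum_e\norm{\beta_n(v_e)}_{3/2}\le C\sum_{x,y\in S}(1+|x-y|)^{2-d}(1+|x-y|)^{1-d+\varepsilon}.
\]
As $3-2d\le-d$, this is at most $C|S|^{1+\varepsilon}$.

\medskip\noindent\textbf{Proof of Proposition \ref{prop:susc}c.}
We may assume that $G$ is real. First let $|G|\le1$. By Theorem~\ref{thm:BL} and $\norm{\alpha_x}_2\le C$,
\[
m_{-1}(G)\le C\sum_x(\E|D_xG|)^{1/2}\le CV^{1/2}\Big(\sum_x\E|D_xG|\Big)^{1/2}.
\]
The function $x\mapsto D_xG$ vanishes outside $\Lambda$. The isoperimetric inequality on $\Z^d$, \eqref{dirichlet} and $d\ge2$ give
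\[
\sum_x\E|D_xG|\le CV^{1/d}\sum_{(x,y)}\E|D_xG-D_yG|\le CV\,\cD(G)^{1/2}.
\]
Hence $m_{-1}(G)\le CV\cD(G)^{1/4}$. Let $\omega=V^{-9/10}$, and apply this to $G'=e^{-L/\omega}G$, which satisfies $|G'|\le1$ and $\cD(G')\le\omega$. We get
\[
\norm{\Pi G\Psi}^2\le e^2\omega\,m_{-1}(G')\le CV\omega^{5/4}=CV^{-1/8}.
\]
If $\norm G_3\le1$, split $G$ at the height $h=V^{1/24}$. Then $\norm{\Pi G\Psi}\le ChV^{-1/16}+h^{-1/2}\le CV^{-1/48}$. \qed

\subsubsection{Proof of Proposition \ref{prop:clt}}

We may assume that $V$ is large and $|s|\le\sqrt V$. Let $\tau=V^\theta$ and $m=10/\theta$. We use Lemma~\ref{lem:trunc} with $S=\Lambda$, and write $\hat\Psi=P\Psi$, $\hat A=PAP$, $\hat b_y=Pb_yP$ and $\hat K=PKP$.

\medskip\noindent\textbf{Step 1: annihilation operators.}
Consider the filter
\[
\varphi(E)=\id(E>0)\,(1-e^{-\tau E})^m\,e^{-E/\tau}=\int\hat\varphi(t)e^{-itE}dt,\qquad
\hat\varphi(t)=\frac{m!\,\tau^m}{2\pi\prod_{j=0}^m(j\tau+\tau^{-1}-it)} .
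\]
It satisfies $\int(1+|t|)|\hat\varphi|\le C\tau$ and $\int_{|t|>\tau^2}|\hat\varphi|\le CV^{-10}$. It is chosen so that $\varphi(L)$ has norm at most $2^m$ on every $L^q(\pi)$. For $E>0$ we have $0\le1-\varphi(E)\le m/(\tau E)+E/\tau$. By \eqref{m1} and the hypothesis on $m_{-1}$,
\begin{equation}\label{filter}
\norm{(1-\varphi(K))A\Psi}^2\le\lr{A\Psi,(1-\varphi(K))A\Psi}\le CV\tau^{-1/2}.
\end{equation}
Put $X_x=\int_{|t|\le\tau^2}\hat\varphi(t)\,b_x^t\,dt$ and $X=\sum_xX_x$. By Lemma~\ref{lem:trunc}, up to errors $\cO(V^{-10})$,
\begin{equation}\label{ann}
X_x\hat\Psi=\varphi(-K)b_x\Psi=0,\qquad X_x^*\hat\Psi=\varphi(K)b_x\Psi,\qquad
X_x\hat b_y\hat\Psi=\int\hat\varphi(t)\,b_x(t)b_y\Psi\,dt .
\end{equation}

\medskip\noindent\textbf{Step 2: the commutator is nearly a number.}
Let $\cC=[X,\hat A]$. It is a sum of $V$ terms, each of norm at most $C\tau^{5d+3}$ and supported within distance $2\tau^5$ of its site. Counting overlapping supports gives
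\begin{equation}\label{count}
\norm{[\cC,\hat A]}+\norm{[\cC^*,[\hat K,\cC]]}\le CV\tau^{24d}=CV^{1.01}.
\end{equation}
We split $\cC\hat\Psi$ into three parts according to its energy.

Since $\hat K\ge0$ and $\hat K\hat\Psi=\cO(V^{-\infty})$, \eqref{count} gives $\lr{\cC\hat\Psi,K\cC\hat\Psi}\le CV^{1.01}$. The part with $K>V^{-9/10}$ thus has norm at most $CV^{0.96}$.

On the range of $\Pi$ we have $e^{itK}=1+\cO(|t|V^{-9/10})$. By \eqref{ann},
\[
\Pi[X_x,\hat b_y]\hat\Psi=\Pi\,b_x\varphi(K)b_y\Psi+\cO(\tau V^{-9/10}).
\]
By Proposition~\ref{prop:cond}c and the $L^5$ bound on $\varphi(L)$, we can write $b_x\varphi(K)b_y\Psi=G\Psi$ with $\norm G_3\le C$. At most $CV\tau^{5d}$ pairs $x,y$ contribute to $\cC$. Proposition~\ref{prop:susc}c therefore gives $\norm{\Pi\cC\hat\Psi}\le CV^{47/48}\tau^{5d}\le CV^{0.99}$.

Finally, \eqref{ann} gives $\lr{\Psi,\cC\hat\Psi}=\lr{A\Psi,\varphi(K)A\Psi}+\cO(1)$. With \eqref{filter}, we conclude that
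\begin{equation}\label{number}
\norm{(\cC-m_0(A))\hat\Psi}\le CV\tau^{-1/2}.
\end{equation}

\medskip\noindent\textbf{Step 3: the characteristic function.}
For $|t|\le1$, $e^{-itA}a_xe^{itA}$ is an affine combination of the $a_y$ whose coefficients have bounded $\ell^1$ norm. All moments of $n_x$ in $e^{itA}\Psi$ are thus bounded. By Duhamel's formula,
\[
F(t):=\lr{\hat\Psi,e^{it\hat A}\hat\Psi}=\lr{e^{itA}}+\cO(V^{-\infty}).
\]
By \eqref{filter} and \eqref{ann}, $\hat A\hat\Psi=X^*\hat\Psi+\cO(V^{1/2}\tau^{-1/4})$ and $X\hat\Psi=\cO(V^{-9})$. Hence
\[
F'(t)=i\lr{\hat\Psi,[X,e^{it\hat A}]\hat\Psi}+\cO(V^{1/2}\tau^{-1/4}).
\]
Taylor's formula gives $[X,e^{it\hat A}]=it\,e^{it\hat A}\cC+\cO(t^2\norm{[\cC,\hat A]})$. With \eqref{count} and \eqref{number},
\[
|F'(t)+t\,m_0(A)F(t)|\le C\big(V^{1/2}\tau^{-1/4}+|t|V\tau^{-1/2}+t^2V^{1.01}\big).
\]
Since $m_0(A)\ge0$, integrating up to $t=s/\sqrt V$ proves the proposition. \qed

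\subsubsection{Proof of Proposition \ref{prop:var}}

\noindent\textbf{Upper bound.}
Let $b_x=a_x+a_x^*-\lr{a_x+a_x^*}$. Let $\chi$ be smooth with $\id_{[1,2]}\le\chi\le\id_{[1/2,4]}$, and let $0<\omega\le1$. Since $\chi(-K/\omega)=0$, the positive semidefinite kernel
\[
\Gamma_{xy}=\lr{b_x\Psi,\chi(K/\omega)b_y\Psi}\quad\text{equals}\quad\int\omega\,\hat\chi(\omega t)\,\lr{[b_x(t),b_y]}\,dt .
\]
By \eqref{cone} and the rapid decay of $\hat\chi$, we have $\Gamma_{xy}=\cO(|x-y|^{-\infty})$ for $|x-y|\ge\omega^{-6}$. Partition $\Lambda$ into sets $S$ by a grid of cubes of side $\lceil\omega^{-6}\rceil$. Cauchy--Schwarz for adjacent cubes and Proposition~\ref{prop:susc}b give
\[
\sum_{x,y\in\Lambda}\Gamma_{xy}\le3^d\sum_S4\omega\,m_{-1}(Q_S)+CV\omega\le CV\omega^{1-6d\varepsilon}.
\]
This is summable over $\omega=2^{-j}$, $j\ge0$. Energies above $1$ contribute at most $m_1(Q_\Lambda)\le CV$ to the variance.

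\medskip\noindent\textbf{Lower bound.}
Let $l_x=U(n_x+\frac12-\rho_x)-|\{y\in\Lambda:y\sim x\}|$. Then $[H,Q_\Lambda]=\sum_x(a_x^*l_x-l_xa_x)$. Choose a sum $G$ of on-site quadratic polynomials in the $n_x$ with $D_xG=l_x$. Then
\[
\lr{KG\Psi,Q_\Lambda\Psi}=\tfrac12\lr{[G,[H,Q_\Lambda]]}=\sqrt\rho\sum_{x\in\Lambda}\E[g_xl_x^2].
\]
By \eqref{shift}, $U=\E[D_xl_x]\le C\norm{l_x}_4$. Also $\norm{l_x}_4^8\le\E[g_xl_x^2]\,\E[l_x^6/g_x]$. Hence $\E[g_xl_x^2]\ge c$. It follows that $cV\le m_2(G)^{1/2}m_0(Q_\Lambda)^{1/2}$, and $m_2(G)\le CV$ by \eqref{m1}. \qed

\subsection{Proof of Theorem \ref{thm:clt}}

(a) We have $\norm B_{\rm HS}^2\le V$. Proposition~\ref{prop:susc}a, \eqref{m1} and \eqref{sumrules} give $\sigma\le C$. Proposition~\ref{prop:clt} and $cV\le N\le CV$ give
\[
|\lr{e^{is\cB}}-e^{-\sigma^2s^2/2}|\le C\min\big\{s^2,\ (1+|s|^3)N^{-\theta/4}\big\},
\]
where the first bound follows from $\sigma\le C$. By Esseen's smoothing inequality \cite[Section~XVI.3]{Fe}, the distance between the two distribution functions is at most
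\[
C\int_{-T}^T\frac{|\lr{e^{is\cB}}-e^{-\sigma^2s^2/2}|}{|s|}\,ds+\frac C{\sigma T}
\]
for every $T>0$. The choice $T=N^{\theta/16}$ proves (a) with $\gamma=\theta/16$.

(b) By \eqref{dirichlet} and Proposition~\ref{prop:cond}a, $m_1(\dG(f))$ lies between $c\norm{\nabla f}_2^2$ and $C\norm{\nabla f}_2^2$. The coefficients of $i[H,\dG(f)]$ are differences of $f$ along edges, so $m_3\le C\norm{\nabla f}_2^2$ by \eqref{m1}. Proposition~\ref{prop:susc}a gives $m_{-1}\le C\norm f_2^2$. Now apply \eqref{sumrules}. \qed

\subsection{Proof of Theorem \ref{thm:cond}}

Write $V^{-1/2}\sum_{x\in\Lambda}a_x=z_0+\mathsf c$, where $z_0\in\R$ and $\lr{\mathsf c}=0$. Then $\cN_0=(z_0+\mathsf c)^*(z_0+\mathsf c)$. Since $\lr{a_x}=\sqrt\rho\,\E[g_x]$, Proposition~\ref{prop:cond}a gives $c\sqrt V\le z_0\le C\sqrt V$. In particular, $\lr{\cN_0}=z_0^2+\lr{\mathsf c^*\mathsf c}\ge cN$.

We have
\[
1+2\lr{\mathsf c^*\mathsf c}+2\lr{\mathsf c^2}=\frac{m_0(Q_\Lambda)}V,\qquad
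\lr{\mathsf c^*\mathsf c}-\lr{\mathsf c^2}=\frac\rho V\,\E[\beta_n(\id_\Lambda)] .
\]
Propositions~\ref{prop:cond}b and~\ref{prop:var} therefore give
\begin{equation}\label{cc}
\lr{\mathsf c^*\mathsf c}\le CV^{(1+\varepsilon)/d}\le CV^{2/5}.
\end{equation}

Let $\mathsf W(u)=e^{u\mathsf c^*-\bar u\mathsf c}$. Then $\cN_0=\mathsf W(-z_0)\,\mathsf c^*\mathsf c\,\mathsf W(z_0)$, and the Weyl relations give
\[
e^{it\cN_0}=e^{iz_0^2\sin t}\,\mathsf W\big(z_0(e^{it}-1)\big)\,e^{it\mathsf c^*\mathsf c}.
\]
Take $t=s/\sqrt N$. By \eqref{cc},
\[
|z_0^2\sin t-t\lr{\cN_0}|\le C(1+|s|^3)V^{-1/10},\qquad
\norm{(e^{it\mathsf c^*\mathsf c}-1)\Psi}^2\le2|t|\lr{\mathsf c^*\mathsf c}\le C|s|V^{-1/10}.
\]
Moreover $z_0(e^{it}-1)=iz_0t+u$ with $|u|\le Cs^2V^{-1/2}$. The operator $\mathsf W(iz_0t+u)$ equals $\mathsf W(iz_0t)\mathsf W(u)$ up to a phase of size at most $z_0|tu|$, and $\norm{(\mathsf W(u)-1)\Psi}\le C|u|V^{1/5}$. Hence
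\[
\Big|\big\langle e^{it(\cN_0-\lr{\cN_0})}\big\rangle-\big\langle e^{itz_0(Q_\Lambda-\lr{Q_\Lambda})/\sqrt V}\big\rangle\Big|\le C(1+|s|^3)V^{-1/20}.
\]
By Propositions~\ref{prop:susc}b and~\ref{prop:clt}, the second expectation is $e^{-\sigma_0^2s^2/2}+\cO((1+|s|^3)N^{-\theta/4})$, where
\begin{equation}\label{sigma0}
\sigma_0^2=\frac{z_0^2\,m_0(Q_\Lambda)}{NV}=\frac{\lr{Q_\Lambda}^2\,\Var[Q_\Lambda]}{4NV^2}.
\end{equation}
By Proposition~\ref{prop:var}, $c\le\sigma_0\le C$.

We conclude by Esseen's inequality as before. On $|s|\le1/N$ we use the crude bound $\lr{\cN_0^2}\le\lr{\cN^2}\le CN^2$. It shows that the two characteristic functions differ by at most $CNs^2$, so this region contributes $\cO(1/N)$. \qed

\end{document}
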